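\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\bG}{\mathbf G}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Singular measures of algebraic translation actions are amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the group of real or $p$-adic points of an absolutely simple algebraic group, and let $\Gamma<G$ consist of matrices with algebraic entries. We show that every measure on $G$ singular to the Haar measure is amenable relative to the subgroups of $\Gamma$ that are not Zariski dense. For algebraic rotations of the sphere, for $\SL_2(\Q)$ acting on the real projective line and for $\SL_2(\Z)$ acting on $\SL_2(\Z_p)$, this says that the orbit relation is hyperfinite for every singular measure. We deduce the Chifan--Ioana theorem for these actions, answering a question of Fr\k{a}czyk, and we prove his conjectured infinitesimal containment for sets close to a compact null set. The main tool is a spectral gap for random walks driven by a finite Markov chain. The size of the gap does not depend on the number of states.
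\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation from sparse sets}
Fr\k{a}czyk \cite{Fr} proved that the Bernoulli shift of a countable group $\Gamma$ is infinitesimally contained in the regular action. This means that the overlaps between translates of small sets can be imitated, up to scaling, by finite subsets of $\Gamma$. For exact groups it implies that small sets are approximately hyperfinite, and it recovers the theorem of Chifan and Ioana \cite{CI} on subrelations. He conjectured that translation actions on compact groups behave in the same way, apart from an obstruction coming from closed subgroups \cite[Conjectures 8.3--8.5]{Fr}. The model case is $\SL_2(\Z)\curvearrowright\SL_2(\Z_p)$. No independence is available there, and the much weaker statement that non-elementary subgroups expand is already a theorem of Bourgain and Gamburd \cite{BGp}.

We settle the limiting case, in which small sets are replaced by null sets, for algebraic subgroups of real and $p$-adic simple groups. Null sets carry many measures of interest: ergodic components of subrelations, singular stationary measures and limits of sparse subgraphs. The result is therefore a classification of measures, and it holds for non-compact groups as well.

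\subsection{Singular measures}
Throughout, $F$ is $\R$ or $\Q_p$, and $\Bbbk\subset F$ is the subfield of algebraic numbers. Let $\bG<\SL_N$ be a connected, absolutely almost simple $\Bbbk$-group. Let $G=\bG(F)$, with Haar measure $\mu$, and let $\Gamma$ be any subgroup of $\bG(\Bbbk)$. Put
\[\Omega:=\bigsqcup_\Lambda\Gamma/\Lambda,\]
where $\Lambda$ runs over the countably many groups $\Gamma\cap\mathbf H$ with $\mathbf H$ a proper algebraic $\Bbbk$-subgroup of $\bG$. Every subgroup of $\Gamma$ that is not Zariski dense lies in some $\Lambda$.

\begin{defn}
A probability measure $\nu$ on a standard Borel $\Gamma$-space $X$ is \emph{$\Omega$-amenable} if there are Borel maps $m_n\colon X\to\Prob(\Omega)$ such that
\[\int\|\gamma m_n(x)-m_n(\gamma x)\|_1\,d\nu(x)\to0\quad\text{for all }\gamma\in\Gamma.\]
\end{defn}

For a closed subgroup $H<G$, we call the $G$-invariant measure class on $G/H$ the Lebesgue class. A measure is \emph{singular} if it is carried by a Lebesgue null set.

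\begin{thm}\label{main}
Let $H<G$ be a closed amenable subgroup, for example the trivial one. Every singular probability measure on $G/H$ is $\Omega$-amenable.
\end{thm}

The subgroups $\Lambda$ cannot be left out. If $\Lambda$ is non-amenable and has compact closure, then the Haar measure of that closure is singular and not amenable. The obstruction disappears under the following condition.
\begin{equation}\tag{$*$}
\text{Every subgroup of $\Gamma$ that is not Zariski dense is amenable.}
\end{equation}
This holds for all $\Gamma$ when $\dim\bG=3$, as for $\SL_2$, $\mathrm{SU}(2)$ and $\mathrm{SO}(3)$. It also holds for subgroups of the norm one group of a central division $\Q$-algebra of prime degree (see \cite{GG}), which include higher rank lattices.

\begin{cor}\label{hyp}
Assume $(*)$, and let $H<G$ be closed and amenable. The orbit relation of $\Gamma\curvearrowright G/H$ is $\nu$-hyperfinite for every singular $\nu$. In particular, if $\Gamma$ is dense in $G$, then the Lebesgue class is the only ergodic invariant measure class that can fail to be hyperfinite.
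\end{cor}

Hyperfiniteness with respect to all measures at once was studied by Conley and Miller \cite{CM}. Greb\'ik and Lutz \cite{GL} related their questions to lossless expansion of small sets. Our proof does not use or establish that property.

\subsection{Infinitesimal containment near null sets}
Let $\Gamma$ act diagonally on $\Omega\times G\times[0,1]$, and trivially on the last factor. Let $\tilde\mu$ be the product of the counting, Haar and Lebesgue measures.

\begin{thm}\label{cont}
Let $Z\subset G$ be compact with $\mu(Z)=0$, let $S\subset\Gamma$ be finite and let $\eps>0$. Then $Z$ has an open neighborhood $U$ with the following property. For all measurable $A_1,\dots,A_k\subset U$ there are $B_1,\dots,B_k\subset\Omega\times G\times[0,1]$ such that
\[|\mu(A_i\cap\gamma A_j)-\tilde\mu(B_i\cap\gamma B_j)|\le\eps\max_l\mu(A_l)\qquad(\gamma\in S,\ 1\le i,j\le k).\]
Under $(*)$, the set $\Omega$ can be replaced by $\Gamma$.
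\end{thm}

This is the approximation predicted by \cite[Conjectures 8.3 and 8.5(1)]{Fr}. The conjectures ask for it for all sets of small enough measure, wherever they lie, and we do not prove that. In the same way, we answer \cite[Question 8.7]{Fr} only in part.

\begin{cor}\label{subexp}
Let $S\subset\SL_2(\Z)$ be finite and symmetric. Suppose that the sets $Q_n\subset\SL_2(\Z/p^n\Z)$ induce an expander family in the Cayley graphs defined by $S$. Let $\nu_n$ be the normalized Haar measure on the preimage of $Q_n$ in $\SL_2(\Z_p)$. Then every weak-$*$ limit of $(\nu_n)$ is absolutely continuous. In particular, if $Q_{n+1}$ reduces into $Q_n$ for all $n$, then the densities of the $Q_n$ are bounded away from zero.
\end{cor}

\subsection{The Chifan--Ioana theorem}
The conclusion below was proved for Bernoulli shifts in \cite{CI} and for $\SL_2(\Z)\curvearrowright\mathbb T^2$ by Ozawa \cite{Oz}. Fr\k{a}czyk asked whether it can be proved for compact actions without first proving infinitesimal containment \cite[Question 8.6]{Fr}.

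\begin{thm}\label{CI}
Assume $(*)$. Let $H<G$ be closed and amenable, and give $G/H$ the Lebesgue class. For every subrelation $\mathcal S$ of the orbit relation of $\Gamma$, there is a countable partition $G/H=X_0\sqcup X_1\sqcup\cdots$ into $\mathcal S$-invariant sets such that $\mathcal S|_{X_0}$ is hyperfinite and $\mathcal S|_{X_i}$ is strongly ergodic for $i\ge1$.
\end{thm}

\subsection{Stationary measures}
Theorem \ref{main} can also be read as a criterion for absolute continuity. Absolutely continuous Furstenberg measures of finitely supported walks were constructed in \cite{Bo2,Le,Ki}, among other works. The next result gives a criterion in terms of entropy and Lyapunov exponents, in any rank.

\begin{cor}\label{furst}
Let $\Gamma<\SL_n(\R)$ be Zariski dense, with algebraic entries. Suppose that $\Gamma$ satisfies $(*)$ and is Gromov hyperbolic, for example free. Consider a finitely supported random walk generating $\Gamma$ as a semigroup, with asymptotic entropy $h$ and Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_n$. If $h>\sum_{i<j}(\lambda_i-\lambda_j)$, then its stationary measure on the full flag variety is absolutely continuous.
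\end{cor}

\subsection{A spectral gap independent of the number of states}
Spectral gap for algebraic dense subgroups is due to Bourgain and Gamburd \cite{BG1,BG2,BGp}, Benoist and de Saxc\'e \cite{BdS} and Salehi Golsefidy \cite{SG1}. The non-compact case is due to Boutonnet, Ioana and Salehi Golsefidy \cite{BISG}. These theorems concern the Haar measure and a fixed walk with independent steps.

A measure that is not $\Omega$-amenable supplies a walk whose transition probabilities depend measurably on the position. We approximate this walk by walks driven by finite Markov chains. As the error tends to zero the number of states tends to infinity, so a gap for each chain separately is of no use. Theorem \ref{gap} gives a gap at high frequencies that depends only on the set of steps and on the spectral radius on $\ell^2(\Omega)$. A singular measure produces almost invariant vectors of arbitrarily high frequency, and this is a contradiction.

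The closest earlier statement we know is the restricted spectral gap of \cite[Theorem B]{BISG}, which concerns specially constructed walks with independent steps. Our proof of Theorem \ref{gap} follows the Bourgain--Gamburd scheme of escape, flattening and mixing. We prove the sum-product input in the form we need, for both fields at once.

\subsection{Structure of the paper}
Section \ref{s-chains} expresses $\Omega$-amenability through reversible chains. Section \ref{s-finite} states the spectral gap theorem and derives Theorem \ref{main} from it. The spectral gap theorem is proved in Section \ref{s-gap}, using a bounded generation result from Section \ref{s-bg}. The remaining results are proved in Section \ref{s-app}, and Section \ref{s-q} lists what stays open.

\section{Reversible chains and relative amenability}\label{s-chains}

From now on $S\subset\Gamma$ is finite and symmetric, and contains $1$.

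\begin{defn}
A \emph{reversible chain} is a family $\theta=(\theta_s)_{s\in S}$ of Borel measures on $G$ such that $s_*\theta_s=\theta_{s^{-1}}$ and $\nu=\sum_s\theta_s$ is a probability measure. We call $\nu$ its stationary measure. Its \emph{spectral radius} is
\[\rho(\theta):=\sup_\psi\sum_{s\in S}\int\langle s\psi(x),\psi(sx)\rangle\,d\theta_s(x),\]
where $\psi\colon G\to\ell^2(\Omega;\R)$ is Borel and $\int\|\psi\|^2d\nu=1$.
\end{defn}

The sum above equals $1-\frac12\sum_s\int\|s\psi(x)-\psi(sx)\|^2d\theta_s$. The next lemma is a relative form of the exhaustion argument of \cite{CFW,Ka1}.

\begin{lem}\label{exhaust}
Let $\nu$ be a quasi-invariant probability measure on $G$. Suppose that $\rho(\theta)=1$ for every reversible chain whose stationary measure is compactly supported and absolutely continuous with respect to $\nu$. Then $\nu$ is $\Omega$-amenable.
\end{lem}
\begin{proof}
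Fix $S$ and $\eps>0$. The measures $e_s:=\min(\nu,s^{-1}_*\nu)$ are equivalent to $\nu$, and $s_*e_s=e_{s^{-1}}$. For $f\colon B\to\ell^1(\Omega)$ put
\[\mathcal E_B(f):=\sum_{s\in S}\int_{B\cap s^{-1}B}\|sf(x)-f(sx)\|_1\,de_s(x).\]

\textbf{Claim.} Let $B$ be relatively compact with $\nu(B)>0$. There are $B'\subset B$ of positive measure and $m\colon B'\to\Prob(\Omega)$ such that $\mathcal E_B(m)\le\eps\nu(B')$, where $m$ is extended by zero.

For $s\ne1$ let $\theta_s$ be the restriction of $e_s/(|S|\nu(B))$ to $B\cap s^{-1}B$. Choose $\theta_1$ so that the stationary measure is $\nu|_B/\nu(B)$. Since $\rho(\theta)=1$, the Cauchy--Schwarz inequality gives a function $f=\psi^2$ with
\[\mathcal E_B(f)<\frac\eps3\int_Bu\,d\nu,\qquad u(x):=\|f(x)\|_1.\]
Let $m_\tau$ equal $f/u$ on $\{u>\tau\}$ and zero elsewhere. For non-zero, non-negative $a,b\in\ell^1(\Omega)$ with $\|a\|_1\ge\|b\|_1$ we have
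\[(\|a\|_1-\|b\|_1)+\|b\|_1\Big\|\frac a{\|a\|_1}-\frac b{\|b\|_1}\Big\|_1\le3\|a-b\|_1.\]
Hence $\int_0^\infty\mathcal E_B(m_\tau)d\tau\le3\mathcal E_B(f)<\eps\int_0^\infty\nu(B\cap\{u>\tau\})d\tau$. Some $\tau$ proves the Claim.

Take a compact set $B_0$ with $\nu(G\setminus B_0)\le\eps/|S|$. Apply the Claim to $B_0$, remove $B'$, and repeat by transfinite induction. After countably many steps a null set remains. Glue the maps obtained, and extend them arbitrarily to $m\colon G\to\Prob(\Omega)$. If $x,sx\in B_0$, then $\|sm(x)-m(sx)\|_1$ is at most twice the corresponding integrand at the step when the first of the two points was removed. Thus $\mathcal E_G(m)\le6\eps$. Now let $S\nearrow\Gamma$ and $\eps\to0$, and use that $e_s$ is equivalent to $\nu$.
\end{proof}

\begin{lem}\label{star}
Assume $(*)$. In the definition of $\Omega$-amenability, the maps $m_n$ can be taken with values in $\Prob(\Gamma)$. Consequently the orbit relation is hyperfinite with respect to any $\Omega$-amenable quasi-invariant measure.
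\end{lem}
\begin{proof}
After truncation, $m=m_n$ takes values in $\Prob(\Omega_0)$ for a finite set $\Omega_0$. For $o=\gamma_o\Lambda\in\Omega$, let $\zeta_o$ be the uniform measure on $\gamma_o\Phi_\Lambda$, where $\Phi_\Lambda$ is a F\o lner set of $\Lambda$. We can choose the F\o lner sets so that $\|s\zeta_o-\zeta_{so}\|_1\le\eps$ for $o\in\Omega_0$ and $s\in S$. Then $m'(x):=\sum_om(x)(o)\zeta_o$ satisfies
\[\|sm'(x)-m'(sx)\|_1\le\|sm(x)-m(sx)\|_1+\eps.\]
Pushing $m'(x)$ forward under $\gamma\mapsto\gamma^{-1}x$ gives Reiter functions for the orbit relation. By \cite{CFW}, the relation is hyperfinite.
\end{proof}

\section{Finite chains}\label{s-finite}

Let $\g$ be the Lie algebra of $G$ and let $d=\dim\g$. Fix a basis of $\g$ defined over $\Bbbk$, and use the corresponding Euclidean norm if $F=\R$ and the maximum norm if $F=\Q_p$. Put $B(r):=\exp\{X\in\g\mid\|X\|<r\}$ for $r\le r_0$. Here $r_0$ is small enough that $\exp$ is a chart and, if $F=\Q_p$, the $B(r)$ are normal subgroups of $B(r_0)$. Let $\varphi_r:=1_{B(r)}/\mu(B(r))$. We identify group elements with Dirac masses, and write $a\lesssim b$ for $a=O(b)$.

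We use the following standard facts. We have $\mu(B(r))\asymp r^d$, and $\|g*\varphi_r-\varphi_r\|_1\lesssim\delta/r$ for $g\in B(\delta)$. If $\|\gamma\|$ is the operator norm on $F^N$, then $\|\Ad\gamma^{\pm1}\|\lesssim\|\gamma\|^{O(1)}$, and $\{\gamma\in G\mid\|\gamma\|\le R\}$ is covered by $O(R^{O(1)})$ left translates of $B(r_0)$.

Let $\Sigma$ be a finite set, and let $(A_s)_{s\in S}$ be non-negative $\Sigma\times\Sigma$ matrices with $A_{s^{-1}}=A_s^{T}$. For a unitary representation $\pi$ of $\Gamma$, the operator $A(\pi):=\sum_sA_s\otimes\pi(s)$ is self-adjoint. Define non-negative measures $\eta_t^{ij}$ on $S^t$ by
\[A(\pi)^t=\big(\pi(\eta_t^{ij})\big)_{i,j\in\Sigma}\quad\text{for all }\pi.\]
They satisfy $\eta^{ij}_{t+t'}=\sum_k\eta_t^{ik}*\eta_{t'}^{kj}$.

\begin{defn}
Let $0<\rho<1$ and $\omega>0$. We call $A$ a \emph{$(\rho,\omega)$-chain} if
\begin{enumerate}
\item $\|\sum_sA_s\|\le1$,
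\item $\|A(\ell^2(\Omega))\|\le\rho$,
\item for some $C_A$ and all $t,i,j$, the support of $\eta_t^{ij}$ lies in $\{\|\gamma\|\le C_Ae^{\omega t}\}$.
\end{enumerate}
\end{defn}

Condition (3) is automatic when $\Gamma$ is relatively compact. By (1), we have $\|A(\pi)\|\le1$ and $\eta_t^{ij}(\Gamma)\le1$. By (2),
\begin{equation}\label{coset}
\eta_t^{ij}(\gamma\Lambda)\le\rho^t\quad\text{for every }\gamma\Lambda\in\Omega.
\end{equation}

\begin{thm}\label{gap}
For every $S$ and $\rho$ there are $c,\omega>0$ with the following property. Let $A$ be a $(\rho,\omega)$-chain, with any number of states, and let $\pi$ be a continuous unitary representation of $G$. Then the spectral projection $\Pi$ of $A(\pi)$ for the interval $[1-c,1]$ satisfies
\[\lim_{r\to0}\big\|\Pi\,(1-1\otimes\pi(\varphi_r))\big\|=0.\]
\end{thm}

We postpone the proof and first deduce Theorem \ref{main}.

\begin{prop}\label{nonsing}
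Let $\theta$ be a reversible chain with compactly supported stationary measure $\nu$. If $\rho(\theta)<1$, then $\nu$ is not singular.
\end{prop}
\begin{proof}
Suppose that $\nu$ is singular. Choose $\rho\in(0,1)$ with $\rho\ge\rho(\theta)$, take $c,\omega$ from Theorem \ref{gap}, and put $\eps=c/4$. Norms of measures are total variation norms.

\emph{A noisy observation of the position.} Let $(x,s)$ be random with law $\theta$. Let $g$ be independent of it, with density $\varphi_r$, and put $z=xg$. The triples $(x,z,s)$ and $(sx,sz,s^{-1})$ have the same law.

Let $\nu_z$ and $\nu_{z,s}$ be the conditional laws of $x$ given $z$ and given $(z,s)$. They are the normalized restrictions of $\nu$ and $\theta_s$ to $zB(r)$. Therefore $s_*\nu_{z,s}=\nu_{sz,s^{-1}}$. Writing $p_a=d\theta_a/d\nu$, we have
\[\E\|\nu_{z,s}-\nu_z\|=\sum_{a\in S}\E\big|p_a(x)-\E(p_a(x)\mid z)\big|.\]
Approximating $p_a$ in $L^1(\nu)$ by continuous functions shows that this tends to $0$ with $r$. Fix $r$ so that it is at most $\eps$.

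\emph{The finite chain.} Take a finite Borel partition $\Sigma$ of the bounded range of $z$, and discard the cells of probability zero. Write $[z]$ for the cell of $z$, put $w_i=\mathbb P([z]=i)$, and let $\nu_i$ be the law of $x$ given $[z]=i$. The map $z\mapsto\nu_z$ takes values in the separable space $L^1(\nu)$, so it can be approximated by simple functions. We can thus arrange that $\E\|\nu_z-\nu_{[z]}\|\le\eps$. We can also arrange that each cell $i$ lies in a set $z_iB(r')$, with $r'$ as small as we wish. The triangle inequality gives
\begin{equation}\label{tv}
\E\|s_*\nu_{[z]}-\nu_{[sz]}\|\le4\eps.
\end{equation}
Define
\[A_a(j,i):=\frac{\mathbb P(s=a,\ [z]=i,\ [sz]=j)}{\sqrt{w_iw_j}}.\]
Then $A_{a^{-1}}=A_a^T$. For a vector $\xi=(\sqrt{w_i}\,v_i)_{i\in\Sigma}$ we have
\begin{equation}\label{form}
\|\xi\|^2=\E\|v_{[z]}\|^2,\qquad\langle A(\pi)\xi,\xi\rangle=\E\langle\pi(s)v_{[z]},v_{[sz]}\rangle.
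\end{equation}

We check that $A$ is a $(\rho,\omega)$-chain. Condition (1) follows from Cauchy--Schwarz. The operator in (2) has non-negative entries, so its norm is the supremum of its quadratic form on real unit vectors. Condition on $g$ and apply the definition of $\rho(\theta)$ to $\psi(x)=v_{[xg]}$. This gives (2). Finally, $A_a(j,i)>0$ implies $az_i\in z_jB(r')^2$. So every $\gamma$ in the support of $\eta_t^{ji}$ lies in $z_jB(r')^{2t}z_i^{-1}$, and (3) holds when $r'$ is small.

\emph{Almost invariant vectors.} Let $\pi$ be the left regular representation of $G$. Take $v_i=(\nu_i*\varphi_\delta)^{1/2}$, and call the resulting unit vector $\xi_\delta$. Convolution on the right commutes with left translations, so
\[\|\pi(s)v_i-v_j\|_2^2\le\|(s_*\nu_i-\nu_j)*\varphi_\delta\|_1\le\|s_*\nu_i-\nu_j\|.\]
By \eqref{tv} and \eqref{form}, we get $\langle A(\pi)\xi_\delta,\xi_\delta\rangle\ge1-c/2$.

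Each $\nu_i$ is singular. If $Z$ is a compact null set with $\nu_i(Z)\ge1-\beta$, then $\|v_i\|_1\le\mu(ZB(\delta))^{1/2}+O(\beta^{1/2})$. Hence $\|v_i\|_1\to0$ as $\delta\to0$. For any fixed $r''$ it follows that $\|\pi(\varphi_{r''})v_i\|_2\le\|\varphi_{r''}\|_2\|v_i\|_1\to0$. By Theorem \ref{gap}, $\|\Pi\xi_\delta\|\to0$. But
\[\langle A(\pi)\xi_\delta,\xi_\delta\rangle\le1-c+c\|\Pi\xi_\delta\|^2,\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $\nu$ by a convex combination of all its translates, we may assume that it is quasi-invariant. For trivial $H$, the theorem follows from Proposition \ref{nonsing} and Lemma \ref{exhaust}.

In general, choose a Borel section $\sigma\colon G/H\to G$ and write $\gamma\sigma(y)=\sigma(\gamma y)h(\gamma,y)$. Consider the image under $(y,h)\mapsto\sigma(y)h$ of the product of $\nu$ with a probability measure in the Haar class of $H$. It is singular, so we get maps $m_n$ on $G$. For a left F\o lner set $\Phi\subset H$, let $\bar m(y)$ be the average of $m_n(\sigma(y)h)$ over $h\in\Phi$. Then $\|\gamma\bar m(y)-\bar m(\gamma y)\|_1$ is at most
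\[\frac1{|\Phi|}\int_\Phi\|\gamma m_n(\sigma(y)h)-m_n(\gamma\sigma(y)h)\|_1\,dh+\frac{|h(\gamma,y)\Phi\,\triangle\,\Phi|}{|\Phi|}.\]
We make both terms small in $L^1(\nu)$ by choosing first $\Phi$ and then $n$.
\end{proof}

\section{Bounded generation}\label{s-bg}

A subset $A$ of a normed space \emph{fills} $(\alpha,\delta)$ if every vector of norm at most $\alpha$ is within $\delta$ of $A$. A subset $A\subset G$ fills $(\alpha,\delta)$ if $B(\alpha)\subset AB(\delta)$. Such ranges can be stacked: if $A$ fills $(\alpha,\delta)$ and $A'$ fills $(\alpha',\delta')$ with $\alpha'\ge\delta$, then $A+A'$, respectively $AA'$, fills $(\alpha,\delta')$.

\begin{prop}\label{bg}
For every $S$ and $\kappa>0$ there is $C_0$ with the following property. For every $M$ there is $C$ such that the following holds for all large $u$. Let $Y=Y^{-1}\subset S^u\cap B(r_0)^2$ contain $1$, have at least $e^{\kappa u}$ elements, and generate a Zariski dense subgroup of $\bG$. Then $Y^C$ fills $(e^{-C_0u},e^{-Mu})$.
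\end{prop}

It is essential that $C_0$ does not depend on $M$. We begin with the corresponding statement for scalars. Results of this kind are due to Bourgain \cite{Bo1} over $\R$ and to Salehi Golsefidy \cite{SG2} over $p$-adic fields. The elimination argument below is the one of Edgar and Miller \cite{EM}, which Bourgain made quantitative.

For $T\subset F$, let $\langle T\rangle_C$ be the set of sums of at most $C$ terms $\pm t_1\cdots t_l$, with $0\le l\le C$ and $t_i\in T$. Write $D(\alpha):=\{x\in F\mid|x|\le\alpha\}$.

\begin{lem}\label{scalar}
For every $\sigma\in(0,1)$ and $L\ge1$ there is $C_0$ with the following property. For every $M$ there is $C$ such that the following holds for all small $r$. If $T\subset D(L)$ is $r$-separated and $|T|\ge r^{-\sigma}$, then $\langle T\rangle_C$ fills $(r^{C_0},r^M)$.
\end{lem}
\begin{proof}
Implied constants depend only on $\sigma$, $L$ and $F$. Let $\mathcal P(k)$ be the following statement:

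\smallskip
\noindent\emph{There are $\xi\in D(1)^k$, $C=O(1)$ and $r^{O(1)}\le\alpha\le O(1)$ such that $\sum_{i=1}^k\xi_i\langle T\rangle_C$ fills $(\alpha,r\alpha)$.}
\smallskip

By the pigeonhole principle, $T-T$ contains an element $a$ with $r\le|a|\le r^{\sigma/2}$. We can stack the multiples of the set in $\mathcal P(k)$ by $1,a,a^2,\dots$. This replaces $(\alpha,r\alpha)$ by $(\alpha,r^M\alpha)$ for any $M$, at the cost of increasing $C$ in terms of $M$. If $k=1$ we can divide by $\xi_1$, and the new $\alpha$ is $O(1)$ because $\langle T\rangle_C$ is bounded. So it suffices to prove $\mathcal P(1)$.

\emph{Step 1: $\mathcal P(k)$ holds for some $k=O(1)$.}
Choose $t_0\in T$ and $R\in[r,2L]$ maximizing $|T\cap(t_0+D(R))|\,R^{-\sigma/2}$, and put $T'=(T-t_0)\cap D(R)$. The maximum is $\gtrsim r^{-\sigma}$ and $|T'|\lesssim R/r$, so $R/r\gtrsim r^{-\sigma/2}$. By maximality, a ball of radius $R'\in[r,R]$ centered in $T'$ contains at most $(R'/R)^{\sigma/2}|T'|$ points of $T'$.

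Let $k=\lceil4/\sigma\rceil$. Take $t,t'$ uniform in $(T')^k$ and $\xi$ uniform in $D(1)^k$, all independent. Then $\mathbb P(\|t-t'\|_\infty\le R')\le(R'/R)^2$. Summing over dyadic $R'$ gives
\[\mathbb P(|\xi\cdot(t-t')|\le r)\lesssim\E\,\frac r{\max(r,\|t-t'\|_\infty)}\lesssim\frac rR.\]
Fix $\xi$ for which this bound holds. By Cauchy--Schwarz, the set $E=\xi\cdot(T')^k+D(r)$ has measure $\gtrsim R$. It is contained in $D(O(R))$.

In a compact group, a symmetric set of measure $\beta$ containing the identity generates its subgroup in at most $3/\beta$ steps, since the translates of the set at every third point of a shortest path are disjoint. We apply this to $E-E$. If $F=\Q_p$, we work in $D(O(R))$ and get a subgroup of bounded index. If $F=\R$, we work in $\R/e\Z$, where $e\in E-E$ and $|e|\asymp R$, and get the whole circle. In both cases a bounded sumset of $E-E$ contains $D(\alpha)$ with $\alpha\asymp R$.

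Hence $\sum\xi_i\langle T\rangle_{O(1)}$ fills $(\alpha,r^{\sigma/3}\alpha)$. Choose $\lambda\in F$ with $r^{\sigma/3}\le|\lambda|\le r^{\sigma/4}$. Concatenating $\xi,\lambda\xi,\dots,\lambda^k\xi$ and stacking proves $\mathcal P(k(k+1))$.

\emph{Step 2: for $k\ge2$, $\mathcal P(k)$ implies $\mathcal P(k-1)$ or $\mathcal P(1)$.}
Put $\delta=(r^2\alpha)^2$. Choose $A=\langle T\rangle_{O(1)}$ so that $\xi\cdot A^k$ fills $(\alpha,\delta)$. For $x\in D(\alpha)$ choose $t(x)\in A^k$ with $|x-\xi\cdot t(x)|\le\delta$, taking $t(x)=0$ if $|x|\le\delta$.

Suppose first that some $s\in(A+A+A)^k$ satisfies $|\xi\cdot s|\le3\delta$ and $\|s\|_\infty\ge\delta^{1/2}$. Say $|s_k|\ge\delta^{1/2}$. Then
\[s_kx=\sum_{i<k}\xi_i\big(s_kt_i(x)-s_it_k(x)\big)+O(\delta).\]
So $\sum_{i<k}\xi_i\langle T\rangle_{O(1)}$ fills $(\delta^{1/2}\alpha,O(\delta))$, which gives $\mathcal P(k-1)$.

Otherwise $\|t(x+y)-t(x)-t(y)\|_\infty<\delta^{1/2}$ whenever $x,y,x+y\in D(\alpha)$. Let $x_0\in D(\alpha)$ have maximal absolute value, and put $\ell=t(x_0)/x_0\in F^k$. We claim that
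\[t(x)=x\ell+O(\delta^{1/2})\quad\text{on }D(\alpha).\]
If $F=\Q_p$, then $t$ induces a homomorphism from the cyclic group $D(\alpha)/D(\delta)$ to $(F/D(\delta^{1/2}))^k$, and the claim follows. If $F=\R$, take $x_0=\alpha$ and let $b$ be the supremum of $\|t(x)-x\ell\|_\infty$ on $[0,\alpha]$. Doubling $x$ when $x\le\alpha/2$, and reflecting in $\alpha/2$ otherwise, gives $b\le b/2+\frac32\delta^{1/2}$. Negative $x$ follow from $t(-x)=-t(x)+O(\delta^{1/2})$.

Since $\xi\cdot\ell=1+O(\delta/\alpha)$, some coordinate satisfies $|\ell_j|\ge1/(2k)$. The values of $t_j$ then show that $A$ fills $(\alpha/(2k),O(r^2\alpha))$. This gives $\mathcal P(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bg}]
We use two standard facts.

\emph{Liouville's inequality.} Fix an integer polynomial, and evaluate it at entries of elements $\gamma\in S^{O(u)}$ and of the matrices $\Ad\gamma$. The value is either zero or at least $e^{-O(u)}$ in absolute value. Indeed, it lies in a fixed number field, and its denominator and its conjugates are at most $e^{O(u)}$.

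\emph{Escape from subvarieties} \cite{EMO}. A polynomial of bounded degree that does not vanish on $\bG$ does not vanish on $Y^{O(1)}$. Indeed, the spaces of such polynomials vanishing on $Y^j$ decrease with $j$, and they are constant from the first repetition on.

\emph{Step 1: the matrix ring.}
Let $\mathcal A_C$ be the set of sums of at most $C$ terms $\pm\Ad g$ with $g\in Y^C$. We show that there is $\alpha=e^{-C_1u}$, with $C_1\ge1$ independent of $M$, such that some $\mathcal A_C$ fills $(\alpha,e^{-Mu})$ in $\End(\g)$.

Put $n=d^2$. By Burnside's theorem and escape, there are $a_1,\dots,a_n\in Y^{O(1)}$ such that the matrices $x_i=\Ad a_i$ form a basis of $\End(\g)$. Let
\[T:=\{d\tr\Ad(a_iy)\mid1\le i\le n,\ y\in Y\}.\]
The $n$ numbers attached to $y$ determine $\Ad y$, and the center of $\bG$ is finite. So $|T|\gtrsim e^{\kappa u/n}$. The set $T$ is bounded, and it is $e^{-O(u)}$-separated by Liouville's inequality. By Lemma \ref{scalar}, some $\langle T\rangle_C$ fills $(e^{-O(u)},e^{-(M+1)u})$, where the first exponent does not depend on $M$.

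To make these scalars act, we use a trace identity of Razmyslov and Zubrilin. For $y=(y_0,\dots,y_n)\in\End(\g)^{n+1}$ consider the Capelli polynomial
\[P_y(x_1,\dots,x_n):=\sum_{\varsigma\in\mathrm{Sym}(n)}\mathrm{sgn}(\varsigma)\,y_0x_{\varsigma(1)}y_1\cdots x_{\varsigma(n)}y_n.\]
It is an alternating $n$-linear map on the $n$-dimensional space $\End(\g)$. Left multiplication by $z$ on that space has trace $d\tr z$. Hence, for all arguments,
\begin{equation}\label{capelli}
d\tr(z)\,P_y(x_1,\dots,x_n)=\sum_{i=1}^nP_y(x_1,\dots,zx_i,\dots,x_n).
\end{equation}

When the $x_i$ are the matrix units, we can choose matrix units $y_j$ for which exactly one term of $P_y$ is non-zero. So $P_y$ is non-zero on our basis for some $y$. As $y$ varies, these values span a non-zero two-sided ideal, which must be $\End(\g)$. By linearity in each $y_j$, we find a basis $E_1,\dots,E_n$ of $\End(\g)$ made of values $P_y(x_1,\dots,x_n)$ with all $y_j\in\{x_1,\dots,x_n\}$.

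Iterating \eqref{capelli} gives $\langle T\rangle_CE_l\subset\mathcal A_{C'}$ for some $C'$ depending on $C$. The $E_l$ are bounded, and their determinant is at least $e^{-O(u)}$ by Liouville's inequality. Step 1 now follows from Cramer's rule.

\emph{Step 2: an element close to the identity.}
By the pigeonhole principle, $Y^2$ contains some $b\ne1$ in $B(O(e^{-\kappa u/d}))$. For large $u$ it is not central. Since $\bG$ is almost simple, $b$ does not commute with all its conjugates. By escape, there is $g\in Y^{O(1)}$ with $[b,gbg^{-1}]\ne1$. This commutator is at distance $O(\|b-1\|^2)$ from $1$. After a bounded number of repetitions we obtain $b_0=\exp X_0\in Y^{O(1)}$ with
\[e^{-C_2u}\le\|X_0\|\le\alpha^3.\]
The lower bound is Liouville's inequality, and $C_2$ does not depend on $M$. We may assume that $M\ge C_2$.

\emph{Step 3: stacking.}
Let $b=\exp X\in Y^{C'}$, and suppose that $\beta=\|X\|$ lies in $[e^{-Mu},\alpha^3]$. There is a constant $c_0>0$, depending only on $\g$, such that every $X'$ with $\|X'\|\le c_0\alpha\beta$ equals $\Phi X$ for some $\Phi\in\End(\g)$ with $\|\Phi\|\le\alpha$. Approximate $\Phi$ within $\beta$ by an element $\sum\pm\Ad g_i$ of $\mathcal A_C$. Then
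\[\prod_ig_ib^{\pm1}g_i^{-1}=\exp\big(X'+O_C(\beta^2)\big).\]
So a bounded power of $Y$ fills $(c_0\alpha\beta,O_C(\beta^2))$.

In particular, this power contains an element $b'=\exp X''$ with $\beta':=\|X''\|\asymp\beta^{3/2}$. The range produced by $b'$ starts at $c_0\alpha\beta'\gtrsim\beta^{11/6}$, which exceeds $O_C(\beta^2)$ for large $u$. The two ranges can therefore be stacked. Starting from $b_0$, we pass below $e^{-Mu}$ after $O(\log M)$ steps. This proves the proposition with $C_0=C_1+C_2+1$.
\end{proof}

\section{Proof of the spectral gap theorem}\label{s-gap}

\subsection{Flattening}
We use the non-commutative Balog--Szemer\'edi--Gowers theorem in the following form.

\begin{thm}[{Tao \cite[Theorem 5.4]{Tao}}]\label{bsg}
Let $D,D'$ be non-empty, open, relatively compact subsets of a unimodular locally compact group, and let $K\ge2$. Suppose that $\|1_D*1_{D'}\|_2^2\ge K^{-1}(\mu(D)\mu(D'))^{3/2}$. Then there are a symmetric open set $V$ and an element $x$ such that
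\[\mu(D\cap xV)\ge K^{-O(1)}\mu(D),\qquad\mu(V^n)\le K^{O(n)}(\mu(D)\mu(D'))^{1/2}\quad(n\ge1).\]
\end{thm}

\begin{prop}\label{flat}
For every $S$, $\rho$ and $\tau>0$ there are $C_*,\omega>0$ with the following property. For every $(\rho,\omega)$-chain and every $\delta$ small enough in terms of the chain, there is $t\le C_*\log(1/\delta)$ such that $\|\eta_t^{ij}*\varphi_\delta\|_2\le\delta^{-\tau}$ for all $i,j$.
\end{prop}
\begin{proof}
We choose the parameters in the following order. Let $C_0$ be given by Proposition \ref{bg} for $\kappa=\frac14\log(1/\rho)$. Choose $\eps_1\in(0,1)$ with $2C_0d\eps_1\le\tau$. Let $C$ correspond to $M=1/\eps_1$. Choose $\eps>0$ small in terms of all of these, and put
\[\Delta=\delta^{-\eps},\quad u=\lceil\eps_1\log(1/\delta)\rceil,\quad t_0=\lceil\log(1/\delta)\rceil,\quad J=\lceil d/\eps\rceil.\]
Finally choose $\omega$ so small that, for small $\delta$ and all $t\le2^Jt_0$, the following holds. The support of $\eta_t^{ij}$ is covered by $\Delta$ left translates of $B(r_0)$, and its elements satisfy $\gamma^{-1}B(\delta/\Delta)\gamma\subset B(\delta/2)$.

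For small $\delta$ we also have $|\Sigma|\le\Delta$. This is the only way in which the number of states enters. In the expressions $\Delta^{O(1)}$ below, the exponent depends only on $\bG$.

Put $N(t):=\max_{i,j}\|\eta_t^{ij}*\varphi_\delta\|_2$. Since $N(t_0)\lesssim\delta^{-d/2}$, it suffices to prove that for $t_0\le t\le2^{J-1}t_0$,
\[N(t)>\delta^{-\tau}\quad\Longrightarrow\quad N(2t)\le N(t)/\Delta.\]
Suppose this fails, and write $N=N(t)$.

\emph{An approximate subgroup.} For $\gamma$ in the support of $\eta_t^{kj}$ we have the pointwise bound $\gamma*\varphi_\delta\lesssim\Delta^d\,\varphi_\delta*\gamma*\varphi_{2\delta}$. So there are $i,k,j$ such that the functions $f=\eta_t^{ik}*\varphi_\delta$ and $f'=\eta_t^{kj}*\varphi_{2\delta}$ satisfy
\[\|f*f'\|_2\ge\Delta^{-O(1)}N.\]
Both functions have $L^1$-norm at most $1$. Both have $L^2$-norm $O(N)$, because $B(2\delta)$ is covered by $O(1)$ right translates of $B(\delta)$.

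The part of $f$ below $\Delta^{-2a}N^2$ has $L^2$-norm at most $\Delta^{-a}N$. The part above $\Delta^aN^2$ has $L^1$-norm $O(\Delta^{-a})$. The same holds for $f'$. By Young's inequality, these parts can be discarded for a suitable $a=O(1)$. Thus the open sets $D=\{f>\Delta^{-2a}N^2\}$ and $D'=\{f'>\Delta^{-2a}N^2\}$ satisfy
\[\mu(D),\mu(D')\le\Delta^{O(1)}N^{-2},\qquad\|1_D*1_{D'}\|_2\ge\Delta^{-O(1)}N^{-3}.\]
Young's inequality then gives $\mu(D)\ge\Delta^{-O(1)}N^{-2}$. By Theorem \ref{bsg}, there are $V$ and $x$ with
\begin{equation}\label{approx}
\int_{xV}f\,d\mu\ge\Delta^{-O(1)},\qquad\mu(V^n)\le\Delta^{O(n)}\delta^{2\tau}.
\end{equation}

\emph{Short words in the approximate subgroup.} Write $f=\sum_l\eta_{t-u}^{il}*\eta_u^{lk}*\varphi_\delta$. By \eqref{approx}, there are $l\in\Sigma$, $\gamma_0\in\Gamma$ and $b\in B(\delta)$ such that the set $\{\gamma\in S^u\mid\gamma_0\gamma b\in xV\}$ has $\eta_u^{lk}$-mass at least $\Delta^{-O(1)}$. Let $Y_0$ be its heaviest part inside one left translate of $B(r_0)$. Since $\eps$ is small,
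\[\eta_u^{lk}(Y_0)\ge\Delta^{-O(1)}\ge\rho^{u/2}.\]
By \eqref{coset}, the set $Y_0$ has at least $\rho^{-u/2}$ elements and lies in no coset $\gamma\Lambda$. Hence $Y:=Y_0^{-1}Y_0$ satisfies the hypotheses of Proposition \ref{bg}, with $2u$ in place of $u$. We conclude that $Y^C$ fills $(e^{-2C_0u},\delta)$. We also have $b^{-1}Yb\subset V^2$.

\emph{The contradiction.} By \eqref{approx}, the set $xV$ meets some $\gamma B(\delta)$ in measure at least $\Delta^{-O(1)}\delta^d$. The same lower bound then holds for the measure of $W:=V^2\cap B(\delta)^2$. There are $\gtrsim(e^{-2C_0u}/\delta)^d$ elements $y\in Y^C$ for which the sets $b^{-1}ybW$ are pairwise disjoint. All these sets lie in $V^{2C+2}$. Therefore
\[\Delta^{-O(1)}\delta^{\tau}\le\mu(V^{2C+2})\le\Delta^{O(C)}\delta^{2\tau}.\]
This is impossible when $\eps$ is small in terms of $\tau$ and $C$.
\end{proof}

\subsection{Mixing}
The next lemma plays the role of the Sarnak--Xue multiplicity bound \cite{SX}. For non-compact groups, a related inequality is proved in \cite{BISG}.

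\begin{lem}\label{mix}
Let $\pi$ be a continuous unitary representation of $G$. If $f\in L^2(G)$ is supported in $B(r_0)$ and $g\in B(r)$, then $\|\pi(f)(\pi(g)-1)\|\lesssim r^{1/4}\|f\|_2$.
\end{lem}
\begin{proof}
\textbf{Case} $F=\Q_p$, or $G$ compact. Let $K=B(r_0)$ if $F=\Q_p$, and $K=G$ otherwise. We may assume that $\pi$ is an irreducible representation of $K$. Schur orthogonality gives $\|\pi(f)\|\lesssim(\dim\pi)^{-1/2}\|f\|_2$. So it is enough to prove
\[\|\pi(g)-1\|\lesssim r(\dim\pi)^2.\]

If $F=\R$ and $\pi$ has highest weight $\lambda$, then $\|\pi(g)-1\|\lesssim r\|\lambda\|$. Weyl's dimension formula gives $\|\lambda\|\lesssim\dim\pi$.

If $F=\Q_p$, let $\mathfrak l$ be the closed unit ball of $\g$ and put $K_n=\exp(p^n\mathfrak l)$. Suppose that $\pi$ is trivial on $K_n$ but not on $K_{n-1}$, with $n$ large. We must show that $\dim\pi\gtrsim p^{n/2}$. For a suitable $m=n/2+O(1)$, the exponential identifies $K_m/K_n$ with $p^m\mathfrak l/p^n\mathfrak l$, equivariantly under $K$. So $\pi|_{K_m}$ contains the character given by a primitive functional $\ell\in\mathfrak l^*/p^{n-m}\mathfrak l^*$, along with its whole $K$-orbit.

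Since $\g=[\g,\g]$, compactness of the unit sphere gives $X\in\mathfrak l$ with $\|\ell\circ\mathrm{ad}X\|\gtrsim1$. For small $s,s'\in\Z_p$, the functionals $\ell\circ\Ad\exp(sX)$ and $\ell\circ\Ad\exp(s'X)$ are then at distance $\gtrsim|s-s'|$. Hence the orbit has $\gtrsim p^{n-m}$ elements.

\textbf{Case} $F=\R$ and $G$ non-compact. Choose $X\ne0$ and $X'$ in $\g$ with $[X',X]=X$. Put $n(b)=\exp(bX)$ and $a(t)=\exp(tX')$. Write $\pi(n(b))=\int e^{ib\xi}dP(\xi)$, and let $I_l=[l,l+1)$.

Let $v,w$ be unit vectors, let $|s|\le1$, and put $v'=(\pi(n(s))-1)v$. Majorize $1_{[-1,1]}$ by a non-negative function whose Fourier transform is bounded and compactly supported. This gives
\[\int_{-1}^1|\langle\pi(n(b)a(t))v',w\rangle|^2db\lesssim\sum_{l\in\Z}\|P(e^tI_l)v'\|^2\,\|P(I_l)w\|^2.\]
For each $l$ and $\xi$, the set of $t\in[0,1]$ with $\xi\in e^tI_l$ has measure $\lesssim\min(1,|\xi|^{-1})$. So
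\[\int_0^1\|P(e^tI_l)v'\|^2dt\lesssim\sup_\xi\,|e^{is\xi}-1|^2\min(1,|\xi|^{-1})\lesssim|s|.\]
Sum over $l$, apply the result to $\pi(x)^{-1}w$, and use the right invariance of $\mu$. We obtain $\int_B|\langle\pi(x)v',w\rangle|^2d\mu(x)\lesssim_B|s|$ for every compact $B\subset G$.

The conjugates of $X$ span $\g$. So for small $r$, every $g\in B(r)$ is a product of $d$ elements $\exp(s_lX_l)$, with $|s_l|\lesssim r$ and $X_l$ fixed conjugates of $X$. Telescoping $\pi(g)-1$ and applying Cauchy--Schwarz gives the bound $O(r^{1/2}\|f\|_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Apply Proposition \ref{flat} with $\tau=1/64$. Let $r$ be small, put $\delta=r^2$, and let $t\le2C_*\log(1/r)$ be the resulting time. After decreasing $\omega$, we may assume that the support of $f=\eta_t^{ij}*\varphi_\delta$ is covered by $\delta^{-\tau}$ left translates of $B(r_0)$.

The function $q_r:=\varphi_{r/2}-\varphi_r$ has mean zero and is supported in $B(r)$. It satisfies $\|\varphi_\delta*q_r-q_r\|_1\lesssim r$. Cut $f$ along the cover and apply Lemma \ref{mix} to each piece. This gives
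\[\|\pi(\eta_t^{ij})\pi(q_r)\|\le\|\pi(f)\pi(q_r)\|+O(r)\lesssim\delta^{-2\tau}r^{1/4}=r^{3/16}.\]
For $r$ small in terms of $|\Sigma|$, we get $\|A(\pi)^t(1\otimes\pi(q_r))\|\le r^{1/8}$. Choose $c>0$, depending only on $C_*$, so that $(1-c)^{-t}\le r^{-1/16}$. Then
\[\|\Pi(1\otimes\pi(q_r))\|\le r^{1/16}.\]
Since $1-\pi(\varphi_r)=\sum_{j\ge0}\pi(q_{2^{-j}r})$ in the strong operator topology, the theorem follows.
\end{proof}

\section{Proofs of the applications}\label{s-app}

\begin{proof}[Proof of Corollary \ref{hyp}]
Apply Theorem \ref{main} and Lemma \ref{star} to a convex combination of all translates of $\nu$. For the last assertion, an ergodic quasi-invariant measure is either singular or absolutely continuous, and a dense subgroup acts ergodically on $G/H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}]
Let $\mathcal M$ be the convex set of continuous maps $m\colon G\to\Prob(\Omega)$ whose values are supported in a common finite set. The function
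\[D_m(x):=\sum_{s\in S}\|sm(x)-m(sx)\|_1\]
is continuous in $x$ and convex in $m$. Every $\nu\in\Prob(Z)$ is singular. By Theorem \ref{main} and approximation in $L^1(\sum_ss_*\nu)$, we have $\inf_{m\in\mathcal M}\int D_m\,d\nu=0$.

It follows that the convex set $\{f\in C(Z)\mid f\ge D_m\text{ for some }m\in\mathcal M\}$ meets the open convex set $\{f<\eps\}$. Otherwise the Hahn--Banach theorem would give $\nu\in\Prob(Z)$ with $\int D_m\,d\nu\ge\eps$ for all $m$. So some $m$ satisfies $D_m<\eps$ on a relatively compact open set $U\supset Z$. Put
\[B_i:=\{(o,x,t)\mid x\in A_i,\ t<m(x)(o)\}.\]
For $\gamma\in S$,
\[\tilde\mu(B_i\cap\gamma B_j)=\int_{A_i\cap\gamma A_j}\Big(1-\tfrac12\|m(x)-\gamma m(\gamma^{-1}x)\|_1\Big)d\mu(x),\]
which gives the required estimate. Under $(*)$, Lemma \ref{star} lets us run the same argument with $\Gamma$ in place of $\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{subexp}]
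Let $\Gamma=\SL_2(\Z)$, and let $h>0$ be a lower bound for the Cheeger constants. Suppose that a limit $\nu$ gives positive mass to a Haar null set $Z$, which we may take $\Gamma$-invariant. By Theorem \ref{main} and Lemma \ref{star}, there is a map $f$, equal to zero off $Z$ and with values in $\Prob(\Gamma)$ on $Z$, such that
\begin{equation}\label{cheeger}
\sum_{s\in S}\int\|sf(x)-f(sx)\|_1\,d\nu<h\int\|f(x)\|_1\,d\nu.
\end{equation}
By approximation, we may instead assume that $f$ is locally constant and non-negative, with values supported in a finite set $\Gamma_0$. Then \eqref{cheeger} holds for some $\nu_n$ such that $f$ factors through $\SL_2(\Z/p^n\Z)$ and $|Q_n|\ge2|\Gamma_0|$.

For $x\in Q_n$ and $y\in\SL_2(\Z/p^n\Z)$, put $f_y(x):=\sum_{\gamma:\gamma y=x}f(x)(\gamma)$. Each $f_y$ is supported on at most $|\Gamma_0|$ points. The co-area formula gives
\[\sum_{s\in S}\ \sum_{x\in Q_n\cap s^{-1}Q_n}|f_y(x)-f_y(sx)|\ge h\sum_{x\in Q_n}f_y(x).\]
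We have $\sum_yf_y(x)=\|f(x)\|_1$ and $\sum_y|f_y(x)-f_y(sx)|\le\|sf(x)-f(sx)\|_1$. Summing over $y$ therefore contradicts \eqref{cheeger}.

If the preimages of the $Q_n$ decrease, then every limit is carried by their intersection. That intersection must have positive Haar measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CI}]
Consider the ergodic decomposition of $\mathcal S$. Almost every component that is not an atom of the decomposition is carried by a Lebesgue null set. By Corollary \ref{hyp}, the orbit relation is hyperfinite for such a component, and hence so is $\mathcal S$. Hyperfiniteness is determined by the ergodic components, so $\mathcal S$ is hyperfinite on the diffuse part. Let $X_0$ be the union of this part and of the hyperfinite atoms, and let $X_i$, $i\ge1$, be the other atoms.

We finish as in \cite{CI} and \cite[Theorem 7.1]{Fr}. Suppose that $\mathcal S|_{X_i}$ is not strongly ergodic. By Jones and Schmidt \cite{JS}, it has a non-singular homomorphism $q$ to a hyperfinite relation $\bigcup_n\mathcal Q_n$ on a non-atomic space, where the $\mathcal Q_n$ are finite and increasing. Each relation $\mathcal S|_{X_i}\cap(q\times q)^{-1}(\mathcal Q_n)$ has diffuse ergodic decomposition, so it is hyperfinite by the first paragraph. Their increasing union $\mathcal S|_{X_i}$ is then hyperfinite, which is a contradiction.
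\end{proof}

\begin{proof}[Proof of Corollary \ref{furst}]
The stationary measure $\nu$ on the flag variety $X$ is unique, so it is either singular or absolutely continuous. Its Furstenberg entropy satisfies $h(X,\nu)\le\sum_{i<j}(\lambda_i-\lambda_j)$, see \cite{LL}. We show that $h(X,\nu)\ge h$ if $\nu$ is singular. The argument is related to one of Nevo and Sageev \cite{NS}.

Theorem \ref{main} and Lemma \ref{star} give asymptotically equivariant maps $X\to\Prob(\Gamma)$. Push them to the Gromov boundary $\partial\Gamma$ by an orbit map and take a weak-$*$ cluster point. We get an equivariant map $m\colon X\to\Prob(\partial\Gamma)$. The measure $\int\delta_x\otimes m(x)\,d\nu(x)$ has the same Radon--Nikodym cocycle as $\nu$. It is therefore stationary, with entropy $h(X,\nu)$.

Its projection to $\partial\Gamma$ is the unique stationary measure there, which realizes the Poisson boundary \cite{Ka2} and so has entropy $h$ \cite{KV}. Entropy does not increase under factor maps. Hence $h\le h(X,\nu)$.
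\end{proof}

\section{Questions}\label{s-q}

Conjecture 8.5 of \cite{Fr} remains open, and so does Question 8.7 for arbitrary sequences $Q_n$. Proposition \ref{flat} at scale $\delta$ tolerates only $\delta^{-\eps}$ states. A subgraph of $\SL_2(\Z/p^n\Z)$ that looks equidistributed at all coarser levels would require about as many states as it has vertices. By Corollary \ref{subexp}, a counterexample would have to be of this nature, in the sense that all its limit measures are absolutely continuous.

We have also not treated products of simple groups, which are needed for the congruence completions in \cite[Conjecture 8.5(2)]{Fr}. Finally, apart from the countability of $\Omega$, algebraicity enters only through Liouville's inequality.

\begin{question}
Does Corollary \ref{hyp} hold for every countable subgroup of $\mathrm{SO}(3)$?
\end{question}

\end{document}
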